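\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}
\newtheorem{defi}{Definition}
\newtheorem{question}{Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dtB}{\partial_t^B}
\newcommand{\jump}[1]{[\![#1]\!]}

\title{On the sharp interface limit of model H}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that weak solutions of the Navier--Stokes/Cahn--Hilliard system (model H) with fixed mobility converge to the Navier--Stokes/Mullins--Sekerka flow, in dimensions two and three, for as long as that flow is smooth. The two fluids may have different viscosities, and the initial data need only converge together with their energy. The proof uses a moving calibration and yields a relative energy estimate of optimal order, which also holds for the Cahn--Hilliard equation.
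\end{abstract}

\section{Introduction}

The standard diffuse interface description of two viscous incompressible fluids of equal density, in a smooth bounded domain $\cO\subset\R^n$ with $n\in\{2,3\}$, is the system
\begin{equation}\label{eq:H}
\begin{aligned}
\partial_t u+u\cdot\nabla u-\dv\big(2\eta(\vp)\DD u\big)+\nabla\pi&=-\vp\nabla\mu, & \dv u&=0,\\
\partial_t\vp+u\cdot\nabla\vp&=\Delta\mu, & \mu&=-\eps\Delta\vp+\tfrac1\eps W'(\vp),
\end{aligned}
\end{equation}
with $u=0$ on $\partial\cO$ and homogeneous Neumann conditions for $\vp$ and $\mu$. Here $u$ is the velocity, $\DD u$ its symmetric gradient, $\vp$ the concentration of one of the fluids, $\mu$ the chemical potential, and $\eps>0$ the thickness of the interface. We assume that the viscosity $\eta$ is bounded and Lipschitz with $\eta\ge\eta_0>0$, and that $W\in C^2(\R)$ satisfies, for some $c>0$,
$$
W(0)=W(1)=0,\qquad W(s)\ge c\,{\rm dist}(s,\{0,1\})^2 .
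$$
The usual example is the quartic potential $s^2(1-s)^2$. The system dissipates the energy
$$
E=\int_\cO\tfrac12|u|^2+e,\qquad e:=\tfrac\eps2|\nabla\vp|^2+\tfrac1\eps W(\vp).
$$

As $\eps\to0$, one expects $\vp$ to approach the characteristic function $\chi$ of a moving open set $\Omega_t$. Write $\Gamma_t=\partial\Omega_t$, and let $\nu$, $H=\dv_{\Gamma_t}\nu$ and $V$ be its outer normal, mean curvature and normal velocity. Formal expansions \cite{AGG} lead to the Navier--Stokes/Mullins--Sekerka system
\begin{equation}\label{eq:MS}
\begin{aligned}
&\partial_tv+v\cdot\nabla v-\dv\big(2\eta(\chi)\DD v\big)+\nabla p=0,\quad \dv v=0,\quad\Delta m=0&&\text{in }\cO\setminus\Gamma_t,\\
&\jump{v}=0,\qquad \jump{2\eta(\chi)\DD v-p\,{\rm Id}}\nu=\sigma H\nu&&\text{on }\Gamma_t,\\
&m=\sigma H,\qquad V=v\cdot\nu+\jump{\partial_\nu m}&&\text{on }\Gamma_t,
\end{aligned}
\end{equation}
with $v=0$ and a homogeneous Neumann condition for $m$ on $\partial\cO$. The bracket $\jump{\cdot}$ is the outer trace minus the inner one, and $\sigma=\int_0^1\sqrt{2W}$.

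\medskip

System \eqref{eq:H} owes its name to the 1977 classification of Hohenberg and Halperin \cite{HH}, and was derived within continuum mechanics by Gurtin, Polignone and Vi\~nals \cite{GPV}. Without the fluid it reduces to the Cahn--Hilliard equation, whose limit was identified formally by Pego \cite{Peg}. Alikakos, Bates and Chen \cite{ABC} justified that limit for solutions which start extremely close to a high order asymptotic expansion. For general data, Chen \cite{Che} obtained convergence of subsequences to a varifold solution, and Le \cite{Le} proved convergence to the classical flow under additional hypotheses on the limiting interface.

Less is known for the coupled system. The limit problem \eqref{eq:MS} is locally well-posed, by a theorem of Abels and Wilke \cite{AW}. Abels and R\"oger \cite{AR} and Abels and Lengeler \cite{AL} extended Chen's compactness theorem, but did not identify the resulting varifold solutions with the classical one. Abels and Marquardt \cite{AM} extended the expansion method to a planar Stokes/Cahn--Hilliard system with constant viscosity. Much more has been achieved when the Cahn--Hilliard equation is replaced by the Allen--Cahn equation \cite{HL,AFM,AFLM}. In the last of these papers, from June 2026, Abels, Fei, Liu and Moser point out that the corresponding convergence result for model H has been open for more than twenty years, and they mention work in progress on it. Our purpose is to prove that convergence for \eqref{eq:H}, that is, for a mobility which does not depend on $\eps$.

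\medskip

We use an idea of Jerrard and Smets \cite{JS}. To compare a weak binormal curvature flow with a smooth one, they extend the unit tangent of the smooth curve to a moving vector field whose length decreases quadratically away from the curve. The mass of the weak solution, minus its pairing with this field, controls both tilt and distance. Its growth is bounded through an identity in which no curvature of the weak solution appears. In our setting, the field will extend the normal $\nu$, and the identity is the following classical one.

\begin{lem}[\cite{LM}]\label{lem:stress}
If $\vp\in H^2(\cO)$ and $\mu=-\eps\Delta\vp+\eps^{-1}W'(\vp)\in H^1(\cO)$, then for every $Y\in C^1_c(\cO,\R^n)$
\begin{equation}\label{eq:stress}
\int\vp\dv(\mu Y)=\int e\dv Y-\eps\nabla\vp\cdot\DD Y\nabla\vp .
\end{equation}
\end{lem}

Spatial integrals without a domain are over $\cO$. We now specify the solutions that we compare.

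\begin{defi}\label{def:weak}
A weak solution of \eqref{eq:H} on $[0,T]$ consists of a divergence free field $u\in C_w([0,T];L^2)\cap L^2(0,T;H^1_0)$ and a function $\vp\in C([0,T];H^1)\cap L^2(0,T;H^2)$, with $W(\vp)\in C([0,T];L^1)$ and $\mu:=-\eps\Delta\vp+\eps^{-1}W'(\vp)\in L^2(0,T;H^1)$, which have the following properties.
\begin{enumerate}
\item For every $I=[t_1,t_2]\subset[0,T]$, every $g\in H^1(\cO\times I)$ and every divergence free $Y\in H^1(I;L^2)\cap L^\infty(I;H^1_0)$,
\begin{align}
\Big[\int\vp g\Big]_{t_1}^{t_2}&=\int_I\!\int\vp\,\partial_tg+(\vp u-\nabla\mu)\cdot\nabla g,\label{eq:w1}\\
\Big[\int u\cdot Y\Big]_{t_1}^{t_2}&=\int_I\!\int u\cdot\partial_tY+\big(u\otimes u-2\eta(\vp)\DD u\big):\nabla Y-\vp\nabla\mu\cdot Y.\label{eq:w2}
\end{align}
\item For every $t\in[0,T]$,
\begin{equation}\label{eq:w3}
E(t)+\int_0^t\!\int2\eta(\vp)|\DD u|^2+|\nabla\mu|^2\le E(0).
\end{equation}
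\end{enumerate}
\end{defi}

\begin{defi}\label{def:smooth}
A smooth flow on $[0,T]$ is a solution of \eqref{eq:MS} in which the nonempty sets $\Omega_t\Subset\cO$ are bounded by a smooth family of closed embedded hypersurfaces, not necessarily connected, and in which $v,p,m$ are smooth up to the boundary in each of the two space-time phases.
\end{defi}

\begin{rem}\label{rem:def}
i) For the quartic potential, weak solutions exist for all times and all data of finite energy, by a Galerkin approximation (see \cite{Boy}, and also \cite{Abe}). They are not known to be unique when $n=3$. Our results apply to all of them.

ii) Integration by parts in each phase shows that a smooth flow satisfies \eqref{eq:w1} and \eqref{eq:w2} with $(v,\chi,m)$ in place of $(u,\vp,\mu)$.
\end{rem}

Our main result is

\begin{thm}[Convergence]\label{thm:conv}
Let $n\in\{2,3\}$, let $(v,\chi,m)$ be a smooth flow on $[0,T]$, and let $(u_\eps,\vp_\eps,\mu_\eps)$ be weak solutions of \eqref{eq:H} on $[0,T]$. Assume that, as $\eps\to0$, $u_\eps(0)\rightharpoonup v(0)$ in $L^2$, $\vp_\eps(0)\to\chi(0)$ in $L^1$, and
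$$
\limsup_{\eps\to0}E_\eps(0)\le\tfrac12\|v(0)\|_2^2+\sigma|\Gamma_0|.
$$
Then $u_\eps\to v$ in $L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$, $\vp_\eps\to\chi$ in $L^\infty(0,T;L^2)$, $\mu_\eps\to m$ in $L^2(0,T;H^1)$, and $\int e_\eps\to\sigma|\Gamma_t|$ uniformly on $[0,T]$.
\end{thm}

Theorem \ref{thm:conv} follows from an estimate at fixed $\eps$, for which we need some notation.

\smallskip
\noindent{\bf The calibration.} Let $d$ be the signed distance to $\Gamma_t$, negative in $\Omega_t$. Fix $r>0$ such that $\{|d|\le4r\}$ stays in $\cO$ and $d$ is smooth on that set, where we write $\nu=\nabla d$. With the profile used in \cite{JS}, we define
$$
\xi:=f(d)\nabla d,\qquad f(z):=(1-z^2/r^2)_+^3 .
$$
Let $\bar\vp$ be the truncation of $\vp$ to $[0,1]$, and set
$$
q:=\frac1\sigma\int_0^{\bar\vp}\sqrt{2W}\in[0,1],\qquad e_\xi:=e+\sigma\,\xi\cdot\nabla q .
$$
Since $\sigma|\nabla q|\le e$, we have $e_\xi\ge0$. Finally, put $U:=u-v$, $\theta:=\vp-\chi$, $M:=\mu-m$, and
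$$
\cS:=\int e_\xi,\qquad\cB:=\int|d|\,|\theta|,\qquad\cE:=\tfrac12\|U\|_2^2+\cS+\cB .
$$

\begin{thm}[Stability]\label{thm:stab}
Let $n\in\{2,3\}$ and let $(v,\chi,m)$ be a smooth flow on $[0,T]$. There exist $\alpha_0,C>0$ such that every weak solution of \eqref{eq:H} with $\alpha:=(\eps+\cE(0))^{1/2}\le\alpha_0$ satisfies
\begin{equation}\label{eq:main}
\sup_{[0,T]}\cE\le C\big(\eps+\cE(0)\big).
\end{equation}
Moreover
\begin{equation}\label{eq:rates}
\begin{aligned}
\|u-v\|_{L^\infty L^2}+\|\vp-\chi\|_{L^\infty L^1}+\|\mu-m\|_{L^2L^6}&\le C\alpha,\\
\|u-v\|_{L^2H^1}+\|\vp-\chi\|_{L^\infty L^2}+\|\mu-m\|_{L^2H^1}&\le C\alpha^{1/2}.
\end{aligned}
\end{equation}
\end{thm}

There are data with $\cE(0)=O(\eps^2)$, and the term $\eps$ in \eqref{eq:main} cannot be replaced by $o(\eps)$; see Section \ref{sect:5}.

The proof also covers the equations without fluid. Their weak solutions and smooth flows are defined as above, with $u=v=0$ and with the momentum equations, including the stress condition on $\Gamma_t$, omitted.

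\begin{thm}[Cahn--Hilliard equation]\label{thm:CH}
For $n\in\{2,3\}$, Theorems \ref{thm:conv} and \ref{thm:stab} hold for the Cahn--Hilliard equation $\partial_t\vp=\Delta\mu$ and the Mullins--Sekerka flow $V=\jump{\partial_\nu m}$.
\end{thm}

The calibration alone does not prove these results. The gradient of $m$ jumps across $\Gamma_t$, while that of $\mu$ makes its transition across the diffuse interface. If the two interfaces lie at a distance $h$ from each other, then $\nabla M$ is of order one between them. This creates an error of size $\int|h|$, whereas $\cE$ controls only $\int h^2$. We shall show that the error is a time derivative, up to terms of the right size. To do so we approximate the diffuse interface by a graph whose velocity can be estimated.

\smallskip
\noindent{\bf Normal coordinates.} Set $\beta:=\jump{\partial_\nu m}$. The field $v+\beta\nu$ has normal component $V$, so its flow defines diffeomorphisms $X_t:\Gamma_0\to\Gamma_t$. Near $\Gamma_t$ we use the coordinates
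$$
x=X(y,z,t):=X_t(y)+z\,\nu(X_t(y),t),\qquad y\in\Gamma_0,\quad|z|<4r,
$$
and write $dx=\gamma\,dy\,dz$. Functions on $\Gamma_0$ or $\Gamma_t$ are extended so as not to depend on $z$. We fix a smooth field $B$, compactly supported in $\cO$, with $B\circ X=\partial_tX$ for $|z|\le3r$. On that set, $\dtB:=\partial_t+B\cdot\nabla$ is the time derivative at fixed $(y,z)$.

\smallskip
\noindent{\bf The height function.} Fix a smooth $\zeta:\R\to[0,1]$, equal to $1$ on $[-r,r]$ and supported in $(-2r,2r)$. For $\ell>0$, define
$$
\hat h(y,t):=\int\zeta(z)\,\theta\,dz,\qquad h:=\exp(\ell^2\Delta_{\Gamma_0})\hat h .
$$
When $|h|\le r$, we let $\chi_h$ be equal to ${\bf 1}_{\{z<h(y,t)\}}$ for $|d|<2r$ and to $\chi$ elsewhere, and we set
$$
N(y,t):=\int\zeta(z)\,|\vp-\chi_h|\,dz .
$$
We call $\ell$ \emph{admissible} at time $t$ if
$$
\eps+\cS(t)+\cB(t)\le\ell^2\le\ell_0^2 ,
$$
where $\ell_0\le1$ is a small constant. The notation $a\lesssim b$ means $a\le Cb$. Both $C$ and $\ell_0$ depend only on $\cO$, $W$, $\eta$, the smooth flow on $[0,T]$, and the choices made above.

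\begin{prop}[Approximation by a graph]\label{prop:graph}
If $\ell_0$ is small enough and $\ell$ is admissible at time $t$, then at that time
\begin{gather}
\|\hat h\|_2+\|h\|_{H^1}\lesssim\ell,\qquad\|h\|_\infty\lesssim\ell^{1/2},\qquad\|\nabla h\|_\infty\lesssim1,\label{eq:h}\\
\|N\|_{L^2(\Gamma_0)}+\|\vp-\chi_h\|_1+\|\vp-\chi_h\|_2^2\lesssim\ell^2,\label{eq:N}\\
\cB\lesssim\|h\|_2^2+\eps^{1/2}\ell+\ell^{11/5}.\label{eq:B}
\end{gather}
\end{prop}

Two features of this construction matter. First, $\hat h$ is an affine function of $\vp$. Its time derivative is therefore bounded in $H^{-1}$ by the mass flux, and bounding $\partial_th$ in $L^2$ costs only one factor $\ell^{-1}$. Second, $N$ is of size $\ell^2$ in $L^2$, and not merely in $L^1$, which pays for that factor. No regularity of the level sets of $\vp$ is needed.

\medskip

Several ingredients come from earlier work. Calibration estimates for hypersurfaces were developed by Fischer and Hensel \cite{FH}, in their proof of weak-strong uniqueness for the two-phase Navier--Stokes equations. From that paper we also borrow two ideas: smoothing a height function at the scale of the square root of the error, and shifting the kink of $v$ by a compensating field. The diffuse functional $\cS$ is due to Fischer, Laux and Simon \cite{FLS}, and was used for Navier--Stokes/Allen--Cahn systems in \cite{HL,AFM}. Fischer, Hensel, Laux and Simon \cite{FHLS} proved weak-strong uniqueness and stability for the Mullins--Sekerka flow itself. They use the regularity theory of varifolds to reduce to the case where the weak interface is exactly a graph. That theorem concerns sharp interfaces, and does not provide an estimate for $\eps>0$. To our knowledge, \eqref{eq:main} is new even for the Cahn--Hilliard equation.

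\medskip

Section \ref{sect:2} contains the proofs of Lemma \ref{lem:stress} and Proposition \ref{prop:graph}. Theorem \ref{thm:stab} is proved in Section \ref{sect:3}, and Theorems \ref{thm:conv} and \ref{thm:CH} in Section \ref{sect:4}. Section \ref{sect:5} deals with optimality and with some cases that we leave open.

\section{Proofs of Lemma \ref{lem:stress} and Proposition \ref{prop:graph}}\label{sect:2}

\noindent{\bf Proof of Lemma \ref{lem:stress}.} Since $H^2\subset L^\infty$, the chain rule gives $\mu\nabla\vp=\nabla e-\eps\dv(\nabla\vp\otimes\nabla\vp)$. Multiply by $Y$ and integrate both sides by parts.\qed

\medskip

\noindent{\bf Proof of Proposition \ref{prop:graph}.} We write $\nabla'$ for the part of the gradient orthogonal to $\nu$. Integrals in $z$ are over $(-2r,2r)$.

\smallskip
{\bf Step 1: Pointwise bounds.} From $\sigma|\nabla q|\le e$ we get $(1-f(d))e\le e_\xi$. As $\cO$ is bounded,
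\begin{equation}\label{eq:c1}
d^2e\lesssim e_\xi,\qquad\text{and also}\qquad\int e=\cS+\sigma\int q\dv\xi\lesssim1 .
\end{equation}
Let $\omega:=\sqrt{2W(\bar\vp)}$, so that $\sigma\nabla q=\omega\nabla\vp$. Where $\vp\notin(0,1)$ we have $\omega=0$ and $e=e_\xi$. For $|d|<3r$,
$$
\frac1{2\eps}\Big(|\eps\nabla\vp+\omega\nu|^2+2W(\vp)-\omega^2\Big)=e+\sigma\partial_zq\le e_\xi+(1-f(d))e\le2e_\xi .
$$
Hence, on that set,
\begin{equation}\label{eq:c2}
\eps|\nabla'\vp|^2\le4e_\xi,\qquad|\nabla q|+\partial_zq\lesssim e_\xi,\qquad\sqrt{2W(\vp)}\le2\sqrt{\eps e_\xi}-\eps\partial_z\bar\vp .
\end{equation}

{\bf Step 2: Bounds along normal lines.} Set $\tau(y):=\int e_\xi\,dz$, so that $\|\tau\|_1\lesssim\ell^2$. Let $\varrho:={\rm dist}(\vp,\{0,1\})$. Since $q$ is a Lipschitz function of $\vp$ which fixes $0$ and $1$,
$$
|\vp-q|+q(1-q)\lesssim\varrho\lesssim\sqrt{W(\vp)} .
$$
The last inequality in \eqref{eq:c2} gives $\int\varrho\,dz\lesssim\eps+\sqrt{\eps\tau}$. For $|d|>r$ we have $\varrho\lesssim\sqrt{\eps e_\xi}$. Therefore
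\begin{equation}\label{eq:rho}
\Big\|\int\varrho\,dz\Big\|_{L^2(\Gamma_0)}+\|\varrho\|_1\lesssim\eps^{1/2}\ell\le\ell^2,\qquad\|\varrho\|_2^2\lesssim\eps .
\end{equation}
In particular $\int|d||q-\chi|\lesssim\ell^2$.

The second inequality in \eqref{eq:c2} and $0\le q\le1$ give $\int|\nabla q|\,dz\lesssim1+\tau$. They also give $|\nabla'q|^2=(|\nabla q|+\partial_zq)(|\nabla q|-\partial_zq)\lesssim e_\xi|\nabla q|$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:lines}
\int|\nabla_yq|\,dz\lesssim\sqrt\tau+\tau,\qquad\text{while}\qquad\int(\partial_zq)_+\,dz\lesssim\tau .
\end{equation}
Thus the set $Z:=\{y:\int(\partial_zq)_+\,dz>\frac14\}$ has measure $|Z|\lesssim\ell^2$.

\smallskip
{\bf Step 3: A Poincar\'e inequality at scale $\ell$.} Since $\dim\Gamma_0\le2$, we can fix $\Lambda\ge1$ so that, for small $\ell_0$, every geodesic ball of radius $\Lambda\ell$ has measure at least $2|Z|$. Cover $\Gamma_0$ by such balls $Q_i$, with bounded overlap and with a subordinate partition of unity satisfying $|\nabla\psi_i|\lesssim\ell^{-1}$. Suppose that $g\in W^{1,1}(\Gamma_0)$ satisfies
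\begin{equation}\label{eq:split}
|\nabla g|\le g'+g'',\qquad\|g'\|_2\lesssim\ell,\qquad\|g''\|_1\lesssim\ell^2,
\end{equation}
and let $g_i$ be its mean on $Q_i$. The Sobolev--Poincar\'e inequality in dimension $n-1\le2$ gives
$$
\|g-g_i\|_{L^2(Q_i)}\lesssim\ell^{\frac{3-n}2}\|\nabla g\|_{L^1(Q_i)}\lesssim\ell\|g'\|_{L^2(Q_i)}+\|g''\|_{L^1(Q_i)} .
$$
Hence $\sum_i\|g-g_i\|_{L^2(Q_i)}^2\lesssim\ell^4$. The function $\tilde g:=\sum g_i\psi_i$ has gradient $\sum(g_i-g)\nabla\psi_i$, so that
\begin{equation}\label{eq:P1}
\|g-\tilde g\|_2\lesssim\ell^2,\qquad\|\nabla\tilde g\|_2\lesssim\ell .
\end{equation}
Since $|Q_i\setminus Z|\ge\frac12|Q_i|$, we also have $|Q_i|^{1/2}|g_i|\lesssim\|g-g_i\|_{L^2(Q_i)}+\|g\|_{L^2(Q_i\setminus Z)}$. Therefore
\begin{equation}\label{eq:P2}
\|g\|_2\lesssim\ell^2+\|g\|_{L^2(\Gamma_0\setminus Z)} .
\end{equation}

{\bf Step 4: Proof of \eqref{eq:h}.} Take $g:=\int\zeta(q-\chi)\,dz$, which satisfies \eqref{eq:split} by \eqref{eq:lines}. Since $|q-\chi|\le1$, we have $g^2\lesssim\int|z||q-\chi|\,dz$, so $\|g\|_2\lesssim\ell$. By \eqref{eq:rho} and \eqref{eq:P1},
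$$
\|\hat h-\tilde g\|_2\lesssim\ell^2,\qquad\|\tilde g\|_{H^1}\lesssim\ell .
$$
The spectral theorem for $\Delta_{\Gamma_0}$, applied separately to $\tilde g$ and $\hat h-\tilde g$, yields
\begin{equation}\label{eq:hh}
\|h-\hat h\|_2\lesssim\ell^2,\qquad\|h\|_{H^k}\lesssim\ell^{2-k}\quad(k=1,2,3).
\end{equation}
Agmon's inequality $\|\cdot\|_\infty^2\lesssim\|\cdot\|_2\|\cdot\|_{H^2}$, applied to $h$ and $\nabla h$, completes the proof of \eqref{eq:h}. In particular $|h|\le r$ for small $\ell_0$.

\smallskip
{\bf Step 5: Proof of \eqref{eq:N}.} Now take
$$
g:=\int\zeta|q-\chi_h|\,dz=\int_{z<h}\zeta(1-q)\,dz+\int_{z>h}\zeta q\,dz .
$$
Then $|\nabla g|\le\int|\nabla_yq|\,dz+|\nabla h|$, so \eqref{eq:split} holds again.

For almost every $y\notin Z$, the function $q$ is absolutely continuous in $z$. Let $z_0$ be the first point of $[-2r,2r]$ at which $q\le\frac12$, with $z_0=2r$ if there is none. Then $q>\frac12$ before $z_0$ and, by the definition of $Z$, $q\le\frac34$ after $z_0$. Thus $|q-{\bf 1}_{\{z<z_0\}}|\le4q(1-q)\lesssim\varrho$. The function ${\bf 1}_{\{z<z_0\}}-\chi_h$ has a constant sign on this line, and $\int\zeta(\vp-\chi_h)\,dz=\hat h-h$. It follows that
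$$
g\le|\hat h-h|+C\int\varrho\,dz\qquad\text{on }\Gamma_0\setminus Z .
$$
By \eqref{eq:P2}, \eqref{eq:hh} and \eqref{eq:rho}, we obtain $\|g\|_2\lesssim\ell^2$, and then $\|N\|_2\lesssim\ell^2$. Finally,
$$
\|\vp-\chi_h\|_1\lesssim\|N\|_1+\cB,\qquad\|\vp-\chi_h\|_2^2\lesssim\|\vp-\chi_h\|_1+\|\varrho\|_2^2 .
$$

{\bf Step 6: Proof of \eqref{eq:B}.} Let $\lambda:=\ell^{1/5}$. From $|\theta|\le|\chi_h-\chi|+|\vp-\chi_h|$ we get
$$
\int_{|d|\le\lambda}|d||\theta|\lesssim\|h\|_2^2+\lambda\ell^2 .
$$
Let $\psi$ be a cut-off which vanishes for $|d|\le\lambda/2$, equals $1$ for $|d|\ge\lambda$, and has $|\nabla\psi|\lesssim\lambda^{-1}$. Set $g:=\psi\,(|q-\chi|-\frac12)_+$. By \eqref{eq:c1} and the bound on $\int|d||q-\chi|$,
$$
|\{g\ne0\}|\lesssim\ell^2/\lambda,\qquad\|g\|_{W^{1,1}(\cO)}\lesssim\ell^2/\lambda^2 .
$$
Since $W^{1,1}(\cO)\subset L^{3/2}(\cO)$, H\"older's inequality gives $\|g\|_1\lesssim\ell^{8/3}\lambda^{-7/3}=\ell^{11/5}$. For $s\in[0,1]$ one has $s\le2(s-\frac12)_++2s(1-s)$. Taking $s=|q-\chi|$, we find $|\theta|\le2g+C\varrho$ for $|d|\ge\lambda$, and we conclude by \eqref{eq:rho}.\qed

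\medskip

We record a consequence for later use. For a function $g$ on $\cO$, set
$$
g^\sharp(y):=\operatorname*{ess\,sup}_{|z|<r}|g|,\qquad\|g\|_*:=\|g\|_{L^6(\cO)}+\|g^\sharp\|_{L^2(\Gamma_0)} .
$$
The Sobolev inequalities on an interval and in $\cO$ give, for $0<\delta\le1$,
\begin{equation}\label{eq:sharp}
\|g^\sharp\|_2\lesssim\delta^{1/2}\|\nabla g\|_2+\delta^{-1/2}\|g\|_2,\qquad\|g\|_*\lesssim\|g\|_{H^1}.
\end{equation}

\begin{lem}\label{lem:strip}
If $\ell$ is admissible, then $\|\vp\|_3\lesssim1$, $\|\theta\|_1+\|\theta\|_2^2\lesssim\ell$, and for every $g$
\begin{equation}\label{eq:strip}
\int(1+|\vp|)\big(|\theta|+|\chi_h-\chi|\big)|g|\lesssim\ell\,\|g\|_* .
\end{equation}
\end{lem}

\begin{proof}
Let $\vp^\flat:=\vp-\bar\vp$. Since $e=e_\xi$ where $\vp^\flat\ne0$, we have $\|\vp^\flat\|_2^2\lesssim\eps\ell^2$ and $\|\vp^\flat\|_{H^1}^2\lesssim\ell^2/\eps$. Thus $\|\vp^\flat\|_3^2\le\|\vp^\flat\|_2\|\vp^\flat\|_6\lesssim\ell^2$. The bounds on $\theta$ follow from \eqref{eq:h} and \eqref{eq:N}. The weight in \eqref{eq:strip} is at most a constant times $|\chi_h-\chi|+|\vp-\chi_h|+|\vp^\flat|^2$. Up to constants, these three terms contribute at most $\|h\|_2\|g^\sharp\|_2$, $\ell\|g\|_2$ and $\ell^2\|g\|_3$ respectively.
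\end{proof}

\section{Proof of Theorem \ref{thm:stab}}\label{sect:3}

We introduce the relative fluxes and the relative viscous stress
$$
J:=\nabla M+\theta(B-v),\qquad F:=J-\vp U,\qquad\Sigma:=2\eta(\vp)\DD u-2\eta(\chi)\DD v .
$$
By \eqref{eq:w1} and Remark \ref{rem:def} ii),
\begin{equation}\label{eq:transport}
\Big[\int\theta g\Big]_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int\theta\,\dtB g-F\cdot\nabla g .
\end{equation}
Choose $g=\zeta(z)g_0(y)/\gamma$ with $g_0\in H^1(\Gamma_0)$, so that $\int\theta g=\int_{\Gamma_0}\hat hg_0$. Since $\int\zeta|\theta|\,dz\le N+|h|$, we find on any interval where $\ell$ is admissible that
\begin{equation}\label{eq:dth}
\|\partial_th\|_{H^{-1}}+\ell\|\partial_th\|_2\lesssim\|\partial_t\hat h\|_{H^{-1}}\lesssim\|F\|_2+\ell .
\end{equation}

The quantity whose evolution we compute is
$$
\cH:=\tfrac12\|U\|_2^2+\int e-\sigma|\Gamma_t|-\int\theta m .
$$
As $|\Gamma_t|=\int\chi\dv\xi$, we have
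$$
\cH=\tfrac12\|U\|_2^2+\cS+\sigma\int(q-\vp)\dv\xi+\int\theta\,(\sigma\dv\xi-m).
$$
The function $\sigma\dv\xi-m$ is Lipschitz and vanishes on $\Gamma_t$. For admissible $\ell$, \eqref{eq:rho} therefore gives
\begin{equation}\label{eq:HE}
|\cH-\cE|\lesssim\cB+\eps^{1/2}\ell .
\end{equation}

\begin{lem}\label{lem:rel}
For all $t\in[0,T]$ we have $\cH(t)\le\cH(0)+\int_0^t\cR$, where $\cR=\cR_0+\cR_1+\cR_2+\cR_3$ and
\begin{align*}
\cR_0&:=\int\vp\dv(\mu B)-\chi\dv(mB)-\theta\,(\dtB m+m\dv B),\\
\cR_1&:=-\int\big(U\otimes U:\nabla v+\theta\,U\cdot\nabla m+\theta M\dv B\big),\\
\cR_2&:=-\int\nabla M\cdot J,\qquad\qquad\cR_3:=-\int\Sigma:\DD U .
\end{align*}
\end{lem}

\begin{proof}
The functions $v$ and $m$ are Lipschitz in space-time, so they are admissible test functions. Use \eqref{eq:w2} with $Y=v$, and multiply the equation for $v$ by $U$. This gives
\begin{multline*}
\frac d{dt}\int\Big(\tfrac12|v|^2-u\cdot v\Big)=\int-U\otimes U:\nabla v+2\eta(\vp)\DD u:\DD v+2\eta(\chi)\DD v:\DD U\\
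+\int\vp\,v\cdot\nabla\mu+\chi\,U\cdot\nabla m .
\end{multline*}
By \eqref{eq:MS}, every $g\in H^1(\cO)$ satisfies
\begin{equation}\label{eq:V}
\int(\chi v-\nabla m)\cdot\nabla g=\int_{\Gamma_t}Vg=\int\chi\dv(gB).
\end{equation}
We have $\sigma\frac d{dt}|\Gamma_t|=\int_{\Gamma_t}Vm$. Taking $g=m$ in \eqref{eq:V} and in \eqref{eq:w1} for both flows, we get
$$
-\frac d{dt}\Big(\sigma|\Gamma_t|+\int\theta m\Big)=\int\nabla\mu\cdot\nabla m-\vp\,u\cdot\nabla m-\theta\,\partial_tm .
$$
Integrate these two identities in time and add them to \eqref{eq:w3}. We obtain $\cH(t)\le\cH(0)+\int_0^t\cR$, where $\cR-\cR_3$ is equal to
$$
\int-U\otimes U:\nabla v-|\nabla M|^2+(\chi v-\nabla m)\cdot\nabla M+\theta\,(v\cdot\nabla M-U\cdot\nabla m-\partial_tm).
$$
By \eqref{eq:V}, the third term has the same integral as
$$
\chi\dv(MB)=\vp\dv(\mu B)-\chi\dv(mB)-\theta\dv(mB)-\theta\dv(MB).
$$
Collecting terms gives the stated expression.
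\end{proof}

The main work lies in the next estimate.

\begin{prop}\label{prop:core}
Suppose that $\ell_0$ is small enough and that $\ell$ is admissible throughout $I=[t_1,t_2]$. There exists a nonnegative $\cD\in L^1(I)$ such that
\begin{equation}\label{eq:Dcontrols}
\|F\|_2+\|M\|_6\lesssim\cD^{1/2}+\ell,\qquad\|\nabla U\|_2+\|\nabla M\|_2\lesssim\cD^{1/2}+\ell^{1/2}
\end{equation}
almost everywhere on $I$, and
\begin{equation}\label{eq:core}
\int_I\big(\cR+\tfrac12\cD\big)\le C\int_I\big(\ell^2+\|U\|_2^2\big)+C\sum_{i=1,2}\big(\ell^2+\|U(t_i)\|_2\big)\|h(t_i)\|_2 .
\end{equation}
\end{prop}

\begin{proof}
A number $\delta\in(0,\frac12]$ will be fixed in Step 7. Until then, constants which depend on it are written $C_\delta$, and the others are independent of it. The symbol $O_2(\ell)$ stands for a function whose norm in $L^2(\cO)$ is at most $C_\delta\ell$. By \eqref{eq:h}, we may take $\ell_0$ so small that $|h|\le\delta r$.

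\smallskip
{\bf Step 1: The calibration term $\cR_0$.} For each $t$, the Euclidean metric in the coordinates $(y,z)$ is the sum of $dz^2$ and a metric in the $y$ variables. Its time derivative is $2\DD B$. For $|d|<3r$ we therefore have
\begin{equation}\label{eq:fermi}
\DD B\,\nu=0,\qquad\dv B=\dtB\log\gamma,\qquad\Delta d=\partial_z\log\gamma .
\end{equation}
By the first identity and \eqref{eq:c2}, $\eps|\nabla\vp\cdot\DD B\nabla\vp|\lesssim e_\xi$ on that set. The same bound holds elsewhere, because there $e=e_\xi$. Lemma \ref{lem:stress} now gives
$$
\int\vp\dv(\mu B)=\int e\dv B+O(\ell^2)=\sigma\int q\dv(\xi\dv B)+O(\ell^2).
$$
On the other hand,
$$
\int\chi\dv(mB)=\sigma\frac d{dt}|\Gamma_t|=\sigma\int_{\Gamma_t}\dv B=\sigma\int\chi\dv(\xi\dv B).
$$
Using \eqref{eq:rho} to replace $q$ by $\vp$, we obtain
$$
\cR_0=\int\theta\,\big(\sigma\dv(\xi\dv B)-\dtB m-m\dv B\big)+O(\ell^2).
$$
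The factor multiplying $\theta$ is Lipschitz in each phase. Recall that $f'(0)=0$, that $m=\sigma\Delta d$ on the interface, and that $\dtB$ is tangent to the interface in space-time. Both traces of this factor on $\Gamma_t$ are thus equal to $\sigma(\partial_z\dv B-\dtB\Delta d)$, which vanishes by \eqref{eq:fermi}. The factor is therefore $O(|d|)$, and
\begin{equation}\label{eq:R0}
|\cR_0|\lesssim\ell^2 .
\end{equation}

{\bf Step 2: Moving the kinks to the graph.} With $\zeta_\delta(z):=\zeta(z/\delta)$, define
$$
K:=\zeta_\delta(z)\big((z-h)_+-z_+\big),\qquad G:=K+\zeta_\delta(z)\,h_+ .
$$
Both functions are supported in $\{|z|\le r\}$, and $G$ vanishes on the graph $\{z=h\}$. They satisfy
\begin{equation}\label{eq:K}
\begin{gathered}
|K|+|G|\lesssim|h|,\qquad|\nabla'K|\lesssim|\nabla h|,\qquad|\dtB G|\lesssim|\partial_th|,\qquad\|K\|_*\lesssim\ell,\\
\nabla K=-(\chi_h-\chi)\nu+O_2(\ell),\qquad\nabla G=-(\chi_h-\chi)\nu+O_2(\ell).
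\end{gathered}
\end{equation}
Since $B-v=\beta\nu$ on $\Gamma_t$, we have $B-v=\beta\nu+O(|h|)$ where $\chi_h\ne\chi$. By \eqref{eq:N}, it follows that $\theta(B-v)=(\chi_h-\chi)\beta\nu+O_2(\ell)$. Hence
\begin{equation}\label{eq:gradM}
\nabla M=J+\nabla(\beta K)+O_2(\ell)=J+\nabla(\beta G)+O_2(\ell).
\end{equation}

Next let $a:=\jump{\partial_\nu v}$. As $v$ is continuous and divergence free, $\jump{\nabla v}=a\otimes\nu$ and $a\cdot\nu=0$. In particular $\|\dv(aK)\|_2\lesssim\ell$. We correct $aK$ to an admissible test field as follows.

Let $Y$ be a field supported in the compact set $\bigcup_t\{|d(\cdot,t)|\le r\}\subset\cO$, and let $\mathsf PY=Y-\nabla\Delta^{-1}\dv Y$ be its Leray projection in $\R^n$. Near $\partial\cO$, the field $\mathsf PY$ is obtained by integrating $Y$ against a smooth kernel, and its flux through $\partial\cO$ is zero. The solution $\mathsf LY$ of the stationary Stokes system in $\cO$ with boundary values $\mathsf PY$ therefore satisfies
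\begin{equation}\label{eq:L}
\|\mathsf LY\|_{H^1(\cO)}\lesssim\|Y\|_{H^{-1}(\R^n)} .
\end{equation}
Set $w:=(\mathsf P-\mathsf L)(aK)$. This field is divergence free and vanishes on $\partial\cO$. Moreover $\|w-aK\|_{H^1}\lesssim\|aK\|_2+\|\dv(aK)\|_2\lesssim\ell$. Thus
\begin{equation}\label{eq:w}
\begin{gathered}
\|w\|_2\lesssim\|h\|_2,\qquad\|w\|_*+\|\nabla'w\|_{L^2(|d|<r)}\lesssim\ell,\\
\nabla w=-(\chi_h-\chi)\jump{\nabla v}+O_2(\ell),\qquad\|\nabla w\|_2\le C_\delta\ell^{1/2}.
\end{gathered}
\end{equation}
By \eqref{eq:h} and \eqref{eq:dth}, $\beta G$ and $w$ belong to the test classes of Definition \ref{def:weak}.

We define
$$
\tilde U:=U-w,\qquad\cD:=\|J\|_2^2+\eta_0\|\nabla\tilde U\|_2^2,\qquad\Theta:=\cD^{1/2}+\ell .
$$
By \eqref{eq:sharp}, \eqref{eq:w} and the inequality $\|\vp U\|_2\le\|\vp\|_3\|U\|_6$,
\begin{equation}\label{eq:U}
\|U\|_*+\|\nabla'U\|_{L^2(|d|<r)}+\|F\|_2\lesssim\Theta .
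\end{equation}

{\bf Step 3: The chemical potential and $\cR_1$.} Apply Lemma \ref{lem:stress} with $Y=\xi$. We have $\nabla\xi=f(d)\nabla^2d+f'(d)\nu\otimes\nu$, with $\nabla^2d\,\nu=0$ and $|f'(d)|\lesssim|d|$. By \eqref{eq:c1} and \eqref{eq:c2},
$$
\int\eps|\nabla\vp\cdot\DD\xi\nabla\vp|\lesssim\int e_\xi+|d|\,e\lesssim\ell .
$$
Since $\|q-\chi\|_1+\|\theta\|_1\lesssim\ell$, we also have
$$
\int e\dv\xi=\sigma\int q\dv(\xi\dv\xi)+O(\ell^2)=\sigma\int_{\Gamma_t}H+O(\ell)=\int\vp\dv(m\xi)+O(\ell).
$$
Therefore $\int\vp\dv(M\xi)=O(\ell)$.

Let $\overline M$ be the mean of $M-\beta K$ over $\cO$. By \eqref{eq:gradM}, \eqref{eq:K} and the Poincar\'e inequality, $\|M-\overline M\|_*\le C_\delta\Theta$. Now
$$
\overline M\int\vp\dv\xi=\int\vp\dv(M\xi)-\int\vp\,(M-\overline M)\dv\xi-\int\vp\,\xi\cdot\big(J-\theta(B-v)\big).
$$
By Lemma \ref{lem:strip}, the right-hand side is at most $C_\delta\Theta$ in absolute value, and $\int\vp\dv\xi=|\Gamma_t|+O(\ell)$. For small $\ell_0$ we conclude that
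\begin{equation}\label{eq:M}
\|M\|_*\le C_\delta\Theta .
\end{equation}
Together with \eqref{eq:strip} and \eqref{eq:U}, this gives
\begin{equation}\label{eq:R1}
|\cR_1|\le C\|U\|_2^2+C_\delta\ell\Theta .
\end{equation}

{\bf Step 4: The diffusive term $\cR_2$.} Insert \eqref{eq:gradM} and write $J=F+\vp U$. By \eqref{eq:K} and Lemma \ref{lem:strip}, $\int|\vp U||\nabla(\beta G)|\le C_\delta\ell\|U\|_*$. Hence
$$
\cR_2\le-\|J\|_2^2-\int F\cdot\nabla(\beta G)+C_\delta\ell\Theta .
$$
The norm $\|\nabla G\|_2$ may be as large as $\ell^{1/2}$, so the middle term cannot be estimated directly. We use \eqref{eq:transport} with $g=\beta G$ instead. Because $G$ vanishes at $z=h$, the moving endpoint makes no contribution in
$$
\frac d{dt}\int(\chi_h-\chi)\beta G=\frac d{dt}\int_{\Gamma_0}\!\int_0^h\beta G\gamma\,dz\,dy=\int(\chi_h-\chi)\big(\dtB(\beta G)+\beta G\dv B\big).
$$
Subtracting this from \eqref{eq:transport}, we obtain
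\begin{multline*}
\int_I\!\int F\cdot\nabla(\beta G)=-\Big[\int(\vp-\chi_h)\beta G\Big]_{t_1}^{t_2}\\
+\int_I\!\int(\vp-\chi_h)\,\dtB(\beta G)-\int_I\!\int(\chi_h-\chi)\beta G\dv B .
\end{multline*}
By \eqref{eq:K}, \eqref{eq:N} and \eqref{eq:dth}, the three spatial integrals on the right are bounded respectively by constant multiples of
$$
\|N\|_2\|h\|_2\lesssim\ell^2\|h\|_2,\qquad\|N\|_2\big(\|\partial_th\|_2+\|h\|_2\big)\lesssim\ell\Theta,\qquad\|h\|_2^2\lesssim\ell^2 .
$$
Therefore
\begin{equation}\label{eq:R2}
\int_I\cR_2\le\int_I\big(-\|J\|_2^2+C_\delta\ell\Theta\big)+C\ell^2\sum_{i=1,2}\|h(t_i)\|_2 .
\end{equation}

{\bf Step 5: The coercive part of $\cR_3$.} We split $\cR_3=-\int\Sigma:\DD\tilde U-\int\Sigma:\DD w$. Since $\eta$ is bounded and Lipschitz, \eqref{eq:w} and \eqref{eq:N} give
$$
\Sigma=2\eta(\vp)\DD\tilde U+\Big(2\eta(\chi_h)\big(\DD v-(\chi_h-\chi)\jump{\DD v}\big)-2\eta(\chi)\DD v\Big)+O_2(\ell).
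$$
The large parenthesis vanishes where $\chi_h=\chi$. In each of the two remaining cases, $0<z<h$ and $h<z<0$, it equals $-(\chi_h-\chi)\jump{2\eta(\chi)\DD v}+O(|h|)$. By \eqref{eq:MS}, the symmetric matrix
$$
S:=\jump{2\eta(\chi)\DD v}-(\jump p+\sigma H)\,{\rm Id}
$$
satisfies $S\nu=0$. As $\dv\tilde U=0$, we may replace $\jump{2\eta(\chi)\DD v}$ by $S$ when pairing with $\DD\tilde U$. If $\nu_h$ is the outer unit normal of the graph, then
$$
\int(\chi_h-\chi)S:\nabla\tilde U=\int_{\{z=h\}}\tilde U\cdot S\nu_h-\int(\chi_h-\chi)\,\tilde U\cdot\dv S .
$$
Since $|S\nu_h|\lesssim|\nabla h|\lesssim1$, this is at most $C\|h\|_{H^1}\|\tilde U^\sharp\|_2\lesssim\ell\Theta$ in absolute value. Finally $2\|\DD\tilde U\|_2^2=\|\nabla\tilde U\|_2^2$, so that
\begin{equation}\label{eq:R3a}
-\int\Sigma:\DD\tilde U\le-\eta_0\|\nabla\tilde U\|_2^2+C_\delta\ell\Theta .
\end{equation}

{\bf Step 6: The remaining part of $\cR_3$.} Test \eqref{eq:w2} with $w$, for both flows:
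\begin{multline}\label{eq:testw}
-\int_I\!\int\Sigma:\DD w=\Big[\int U\cdot w\Big]_{t_1}^{t_2}\\
+\int_I\!\int(\vp\nabla\mu-\chi\nabla m)\cdot w-(u\otimes u-v\otimes v):\nabla w-U\cdot\partial_tw .
\end{multline}
The endpoint terms are bounded by $C\|U\|_2\|h\|_2$. We have $\vp\nabla\mu-\chi\nabla m=\vp J+\theta(\nabla m-\vp(B-v))$, so the capillary term is $O(\ell\Theta)$ by Lemma \ref{lem:strip} and \eqref{eq:w}. For the convective term, the same two results give
$$
\int\big(|U|+|U|^2\big)|\nabla w|\le C_\delta\ell\|U\|_*+\|U\|_4^2\|\nabla w\|_2\le C_\delta\big(\ell\Theta+\ell^{1/2}\Theta^2\big).
$$

For the last term in \eqref{eq:testw}, note that
$$
\partial_t(aK)=K\dtB a-B\cdot\nabla(aK)-a\,\zeta_\delta{\bf 1}_{\{z>h\}}\partial_th .
$$
Pair this with a field $Y\in H^1(\cO)$. The first two terms contribute at most $C_\delta\ell\|Y\|_*$. The third contributes $-\int_{\Gamma_0}g\,\partial_th$, where $g:=\int_h^r\zeta_\delta\,a\cdot Y\gamma\,dz$. The support of $\zeta_\delta$ has length $O(\delta)$ and $|\nabla h|\lesssim1$, so
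$$
\|g\|_{H^1(\Gamma_0)}\lesssim\delta^{1/2}\|\nabla'Y\|_{L^2(|d|<r)}+\|Y^\sharp\|_2 .
$$
By the $H^{-1}$ bound in \eqref{eq:dth} and by \eqref{eq:U},
\begin{equation}\label{eq:dtaK}
\Big|\int Y\cdot\partial_t(aK)\Big|\le C_\delta\ell\|Y\|_*+C\Theta\big(\delta^{1/2}\|\nabla'Y\|_{L^2(|d|<r)}+\|Y^\sharp\|_2\big).
\end{equation}
In particular $\|\partial_t(aK)\|_{H^{-1}}\le C_\delta\Theta$. Since $U$ is orthogonal to gradients,
$$
\int U\cdot\partial_tw=\int U\cdot\partial_t(aK)-\int U\cdot\mathsf L\,\partial_t(aK).
$$
Applying \eqref{eq:sharp} to $\tilde U$ gives $\|U^\sharp\|_2\le C\delta^{1/2}\Theta+C_\delta(\ell+\|U\|_2)$. From \eqref{eq:dtaK} with $Y=U$ and from \eqref{eq:L}, we deduce
$$
\Big|\int U\cdot\partial_tw\Big|\le C\delta^{1/2}\Theta^2+C_\delta\Theta\big(\ell+\|U\|_2\big).
$$

{\bf Step 7: Choice of $\delta$ and conclusion.} Add \eqref{eq:R0}, \eqref{eq:R1}, \eqref{eq:R2}, \eqref{eq:R3a} and the bounds of Step 6. Apart from the endpoint terms which appear in \eqref{eq:core}, $\int_I(\cR+\cD)$ is at most
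$$
\int_I\Big(\big(C\delta^{1/2}+C_\delta\ell^{1/2}\big)\Theta^2+C_\delta\Theta\big(\ell+\|U\|_2\big)+C\|U\|_2^2\Big).
$$
Fix first $\delta$ and then $\ell_0$ so that $C\delta^{1/2}+C_\delta\ell_0^{1/2}\le\frac18$. Since $\Theta^2\le2\cD+2\ell^2$, Young's inequality yields \eqref{eq:core}. The bounds \eqref{eq:Dcontrols} follow from \eqref{eq:U}, \eqref{eq:M}, \eqref{eq:w} and $\|\theta\|_2\lesssim\ell^{1/2}$.
\end{proof}

\medskip

\noindent{\bf Proof of Theorem \ref{thm:stab}.} We shall decrease $\ell_0$ once more, which does not affect the constants obtained so far. Assume $\alpha<\ell_0$. The function $\cS+\cB$ is continuous in time, so there is a largest $T_*\in(0,T]$ such that $\eps+\cS+\cB\le\ell_0^2$ on $[0,T_*]$. For $t\le T_*$, set
$$
\ell(t)^2:=\eps+\sup_{[0,t]}(\cS+\cB),\qquad A(t):=\eps+\sup_{[0,t]}\cE+\int_0^t\|F\|_2^2<\infty .
$$
The number $\ell(t)$ is admissible on $[0,t]$, and $\ell(t)^2\le A(t)$.

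Let $0<\kappa\le1$ and $0\le t_1\le t_2\le\min(t_1+\kappa,T_*)$, and write $A_i:=A(t_i)$. Apply Proposition \ref{prop:core} on $[0,t_1]$ with $\ell=\ell(t_1)$. With \eqref{eq:HE} and \eqref{eq:h}, it gives, for a fixed $c>0$,
\begin{equation}\label{eq:past}
\cH(0)+\int_0^{t_1}\big(\cR+c\|F\|_2^2\big)\le CA_1,\qquad\|\hat h(t_1)\|_2^2\le CA_1 .
\end{equation}

Now take $\ell=\ell(t_2)$ and $t\in[t_1,t_2]$. The function $\hat h$ does not depend on $\ell$. Hence \eqref{eq:past} and \eqref{eq:dth} give $\|\hat h(t)\|_{H^{-1}}\lesssim A_1^{1/2}+\kappa^{1/2}A_2^{1/2}$, and so
$$
\|h(t)\|_2^2\le\|h(t)\|_{H^1}\|h(t)\|_{H^{-1}}\lesssim\vartheta^2A_2,\qquad\vartheta:=(A_1/A_2)^{1/4}+\kappa^{1/4}\le2 .
$$
Since $\eps\le A_1$, we deduce from \eqref{eq:HE} and \eqref{eq:B} that
$$
|\cH(t)-\cE(t)|\le C\big(\vartheta+\ell_0^{1/5}\big)A_2 .
$$
Proposition \ref{prop:core} on $[t_1,t]$ gives $\int_{t_1}^t(\cR+c\|F\|_2^2)\le C\vartheta A_2$. Combine these two bounds with \eqref{eq:past} and Lemma \ref{lem:rel}, and take the supremum over $t$. The result is
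$$
A_2\le CA_1+CA_1^{1/4}A_2^{3/4}+C\big(\kappa^{1/4}+\ell_0^{1/5}\big)A_2 ,
$$
with $C$ independent of $\kappa$ and $\ell_0$. Fix these two numbers so that the last term is at most $\frac12A_2$. Young's inequality then gives $A_2\le CA_1$.

After at most $1+T/\kappa$ such steps we obtain $A(T_*)\le CA(0)=C\alpha^2$. If $\alpha_0$ is small enough, this is less than $\ell_0^2$, and continuity forces $T_*=T$. This proves \eqref{eq:main}.

Finally, apply Proposition \ref{prop:core} on $[0,T]$ with $\ell=\ell(T)\lesssim\alpha$. By Lemma \ref{lem:rel} and \eqref{eq:HE}, $-\int_0^T\cR\le\cH(0)-\cH(T)\le C\alpha^2$. Hence $\int_0^T\cD\lesssim\alpha^2$, and \eqref{eq:rates} follows from \eqref{eq:Dcontrols} and Lemma \ref{lem:strip}.\qed

\section{Proofs of Theorem \ref{thm:conv} and Theorem \ref{thm:CH}}\label{sect:4}

\noindent{\bf Proof of Theorem \ref{thm:conv}.} At time $0$ we have $\cB\to0$, and $q\to\chi$ in $L^1$. In the identity
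$$
\tfrac12\|U\|_2^2+\cS=E_\eps-\int u_\eps\cdot v+\tfrac12\|v\|_2^2-\sigma\int q\dv\xi ,
$$
the upper limit of the right-hand side at time $0$ is nonpositive by assumption. Thus $\cE(0)\to0$, and Theorem \ref{thm:stab} applies for small $\eps$ with $\alpha\to0$. The convergence of $u_\eps$, $\vp_\eps$ and $\mu_\eps$ follows from \eqref{eq:rates}. That of the interfacial energy follows from $\int e_\eps-\sigma|\Gamma_t|=\cS+\sigma\int(q-\chi)\dv\xi$.\qed

\medskip

\noindent{\bf Proof of Theorem \ref{thm:CH}.} Section \ref{sect:2} does not use the evolution equations. In Section \ref{sect:3}, the momentum equations are tested only against $v$, $U$ and $w$, and the stress condition is otherwise used only to estimate $\cR_3$. When $u=v=0$, these three fields and $\cR_3$ all vanish. The proofs therefore apply as they stand, with $F=J$ and with Steps 5 and 6 of Proposition \ref{prop:core} omitted.\qed

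\section{Additional results and open questions}\label{sect:5}

\subsection{Examples of data and optimality}

Every smooth flow admits data to which Theorem \ref{thm:conv} applies. Let $Q$ solve $Q'=-\sqrt{2W(Q)}$ with $Q(0)=\frac12$, and take $u(0)=v(0)$ and $\vp(0)=Q(d/\eps)$. Then $e_\xi=(1-f(d))\,e$ at time $0$. Since $Q$ approaches its limits exponentially, $\cE(0)=O(\eps^2)$. Theorem \ref{thm:stab} gives $\cE=O(\eps)$ on $[0,T]$ for these data, and this loss really occurs.

\begin{prop}\label{prop:opt}
Let $W$ be the quartic potential. Under the assumptions of Theorem \ref{thm:conv},
$$
\liminf_{\eps\to0}\ \frac1\eps\int_0^T\cS\,dt>0 .
$$
\end{prop}

\begin{proof}
The mean curvature of a closed hypersurface does not vanish identically, and $m$ is continuous. We can thus choose $g\in C_c^\infty(\cO\times(0,T))$, supported away from the interface, with $\iint mg=1$. On the support of $g$ we have $e\le C_ge_\xi$ by \eqref{eq:c1}. Since $|W'|\lesssim\sqrt W+W$,
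$$
\Big|\int\mu_\eps g\Big|=\Big|\int\eps\nabla\vp_\eps\cdot\nabla g+\tfrac1\eps W'(\vp_\eps)g\Big|\le C_g\big((\cS/\eps)^{1/2}+\cS\big).
$$
By Theorem \ref{thm:conv}, $\iint\mu_\eps g\to1$. Integration in time and the Cauchy--Schwarz inequality give the claim.
\end{proof}

This lower bound reflects the deviation of $\vp$ from the wells inside the two phases. It says nothing about the position of the interface, for which formal expansions suggest a smaller error than the one in \eqref{eq:rates}.

\begin{question}
For data with $\cE(0)=O(\eps^2)$, is $\|u-v\|_{L^\infty L^2}+\|\vp-\chi\|_{L^\infty L^1}$ of smaller order than $\eps^{1/2}$?
\end{question}

\subsection{Other settings}

The bound on $N$ in \eqref{eq:N} rests on the embedding $W^{1,1}(\Gamma_0)\subset L^2(\Gamma_0)$, which fails when the interface has dimension three or more.

\begin{question}
Does \eqref{eq:main} hold for the Cahn--Hilliard equation when $n\ge4$?
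\end{question}

Equality of the two densities is used in Step 6 of Proposition \ref{prop:core}. There, $\partial_tw$ is paired with the relative momentum, which in our case has square integrable tangential derivatives. For unequal densities the momentum varies sharply across the diffuse interface, and our estimate no longer applies.

\begin{question}
Does Theorem \ref{thm:conv} extend to the model of Abels, Garcke and Gr\"un \cite{AGG} for fluids of different densities, or to interfaces which meet $\partial\cO$?
\end{question}

\end{document}
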